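\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\F}{\mathbf{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\fix}{\mathrm{fix}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\defi}{\stackrel{\mathrm{def}}{=}}

\begin{document}

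\title{Sofic Approximations of One-Relator Groups\\ from Random Permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
If two permutations $\alpha$ and $\beta$ of a finite set satisfy $\alpha^{\alpha^{\beta}}=\alpha^{2}$, then $\alpha$ is the identity. Still, there are pairs which satisfy this equation at almost all points, while each word that the equation does not force to be trivial moves almost all points. We prove that such almost-solutions exist for every equation: all one-relator groups are sofic. This answers a question of N.~Brown.

More generally, consider the class of countable groups all of whose probability measure preserving actions are sofic. We show that it is closed under adjoining a generator together with a relation involving it, provided that the coefficients of the relation generate a locally indicable group. Consequently, the class contains all one-relator groups and is closed under one-relator products of locally indicable groups, and all one-relator quotients of orientable surface groups are sofic. The almost-solutions are obtained by rerouting edges in a random cover of a free product. In a quantitative version, their fixed points are controlled by the Euler characteristic estimates of Puder and Zimhoni.
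\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

A single equation illustrates the problem. Write $\alpha^{\beta}=\beta^{-1}\alpha\beta$, and look for permutations $\alpha,\beta\in S_N$ with $\alpha^{\alpha^{\beta}}=\alpha^{2}$. Baumslag \cite{Bau69} showed that every solution has $\alpha=1$, although $a$ has infinite order in the group $\gen{a,b\mid a^{a^{b}}=a^{2}}$. So the homomorphisms from this group to $S_N$, random or not, reveal very little about it. The picture changes if the equation may fail at a small proportion of the $N$ points: one can then find permutations which locally imitate the action of the group on itself \cite{Ban11}. Groups that can be imitated in this way are called sofic \cite{Gro99,Wei00}.

\begin{defn}[Sofic groups]\label{def:sofic}
A countable group $G$ is \textbf{sofic} if there are non-empty finite sets $\Omega_n$ and maps $\sigma_n\colon G\to\Sym(\Omega_n)$ with the following two properties. For all $g,g'\in G$, the permutations $\sigma_n(gg')$ and $\sigma_n(g)\sigma_n(g')$ differ at $o(|\Omega_n|)$ points. For all $g\ne1$, the permutation $\sigma_n(g)$ has $o(|\Omega_n|)$ fixed points.
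\end{defn}

A one-relator group is a group $\F/\ncl{w}$, where $\F$ is a finitely generated free group and $w\in\F$. N.~Brown asked whether all of these groups are sofic (see \cite{Pes08,Ban11}). To the best of our knowledge, the answer was known only under additional hypotheses, which we review in Section \ref{subsec:related}. We show that no hypothesis is needed.

\begin{thm}\label{thm:sofic}
Every one-relator group is sofic.
\end{thm}

The standard consequences of soficity now apply to all one-relator groups.

\begin{cor}\label{cor:standard}
Every one-relator group is surjunctive \cite{Gro99,Wei00}, is hyperlinear, and satisfies L\"uck's determinant conjecture \cite{ES05}. A one-relator group which is not residually finite is not stable in permutations \cite{GR09}.
\end{cor}

\subsection{Fixed points in a random almost-solution}

Our quantitative result uses the work of Puder and Zimhoni \cite{PZ22} on a uniformly random homomorphism $\varphi\colon\Gamma\to S_N$, where $\Gamma$ is a free product of finite groups, finitely generated free groups and orientable hyperbolic surface groups. They view $\varphi$ as a random cover of a graph of spaces. They show that a compact sub-cover embeds in it, on average, $\Theta(N^{\chi})$ times, where $\chi$ is the Euler characteristic of the corresponding subgroup. Among the consequences is the following, in which $\fix$ counts fixed points.

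\begin{thm}[{\cite[Prop.~1.2 and Thm.~1.4]{PZ22}}]\label{thm:PZ}
Let $\Gamma$ and $\varphi$ be as above and let $\gamma\in\Gamma$. If $\gamma$ has finite order $q$, then $\E[\fix\,\varphi(\gamma)]=O(N^{1/q})$. If $\gamma$ has infinite order, then $\E[\fix\,\varphi(\gamma)]$ converges as $N\to\infty$ to a positive integer, the number of subgroups of Euler characteristic zero containing $\gamma$.
\end{thm}

We transfer these estimates to an arbitrary one-relator group, at the price of violating the relation at a small proportion of the points. This gives a quantitative form of Theorem \ref{thm:sofic}.

\begin{thm}\label{thm:stats}
Let $1\ne w\in\F$, let $G=\F/\ncl{w}$ and let $\varepsilon>0$. There exist $D\in\Z_{\ge1}$ and, for every $N$, a random homomorphism $\Phi_N\colon\F\to S_{DN}$ such that:
\begin{enumerate}
\item The permutation $\Phi_N(w)$ always fixes at least $(1-\varepsilon)DN$ points.
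\item If $\gamma\in\F$ has infinite order in $G$, then $\E[\fix\,\Phi_N(\gamma)]$ converges as $N\to\infty$ to a non-negative integer.
\item If $\gamma\in\F$ has finite order $q\ge2$ in $G$, then $\E[\fix\,\Phi_N(\gamma)]=O(N^{1/q})$.
\end{enumerate}
\end{thm}

\subsection{Sofic actions and one-relator products}

The argument gives more than soficity of the group. P\u{a}unescu \cite{Pau11} defined soficity of a probability measure preserving action; we recall the definition in Section \ref{sec:models}. Call a countable group \textbf{action-sofic} if all of its probability measure preserving actions are sofic. Such a group is sofic. Amenable groups are action-sofic, and so are free products of action-sofic groups. Recall also that a group is \textbf{locally indicable} if each of its non-trivial finitely generated subgroups maps onto $\Z$. Our main result is the following closure property.

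\begin{thm}\label{thm:main}
Let $A$ be an action-sofic group, let $A_0\le A$ be locally indicable, and let $\gen{x}$ be infinite cyclic. If $w\in A_0*\gen{x}$ is not conjugate into $A_0$, then $(A*\gen{x})/\ncl{w}$ is action-sofic.
\end{thm}

The word $w$ may be a proper power, and its exponent sum in $x$ is arbitrary. In the next statement, a \emph{Magnus subgroup} of $\F/\ncl{w}$ is a subgroup $M\le\F$, generated by part of a basis, such that $w$ is not conjugate into $M$. It embeds in $\F/\ncl{w}$ by Magnus' Freiheitssatz.

\begin{cor}\label{cor:products}
The following groups are action-sofic:
\begin{enumerate}
\item every one-relator group;
\item every amalgam $A*_MQ$, where $A$ is action-sofic and $M$ is a Magnus subgroup of a one-relator group $Q$;
\item every one-relator product $(A*B)/\ncl{w}$, where $A$ and $B$ are locally indicable and action-sofic, and $w$ is not conjugate into $A$ or into $B$.
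\end{enumerate}
\end{cor}

For instance, the factors in the third item may be free groups, orientable surface groups or torsion-free nilpotent groups. If $w$ is not a proper power, the resulting group is again locally indicable (Theorem \ref{thm:BH} below). So the construction can be iterated, and it yields groups defined by arbitrarily many relations. We also obtain a complete answer for the torsion-free groups considered in \cite{PZ22}.

\begin{thm}\label{thm:surface}
Let $\Gamma$ be a free product of finitely many groups, each of which is a finitely generated free group or the fundamental group of a closed orientable surface of genus at least $2$. Then $\Gamma/\ncl{\gamma}$ is sofic for every $\gamma\in\Gamma$.
\end{thm}

\subsection{Overview of the paper}

\subsubsection*{Outline of the proof}

Consider a torsion-free group $G=\F/\ncl{w}$ and a letter $x$ occurring in $w$. A random cover of the bouquet of circles has few short cycles, because the image of a closed non-backtracking path has Euler characteristic at most zero. This is the easy half of soficity: elements that are non-trivial in $G$ have few fixed points. The difficulty is that $w$ has few fixed points as well.

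We therefore reroute $x$-edges. To each lift of $w$ we assign one of the $x$-edges it traverses, and we redirect this edge so that the lift closes up. The new edge is a shortcut for an old path which spells the same element of $G$. Hence no cycle that is essential in $G$ is created, as long as the old paths have bounded length. However, each $x$-edge lies on several lifts of $w$, so closing one lift may reopen another.

Local indicability tells us in which order to proceed. It provides subgroups $H_1\ge H_2\ge\dots\ge H_p$ of $G$ and homomorphisms $\phi_i\colon H_i\to\Z$ which single out one occurrence of $x$ in $w$ as lexicographically highest. Reducing the $\phi_i$ modulo a large number $M$, we get an action of $G$ on a probability space carrying a height function with finitely many values. Outside a set of measure $O(1/M)$, the edge assigned to a lift of $w$ is higher than the other $x$-edges on that lift. We can then close the lifts in order of increasing height, in a bounded number of rounds.

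The heights need not come from a finite action of $G$. They only have to be imitated by a finite action of the \emph{free} group. For this we use random covers with colored vertices, to which the count of sub-covers from \cite{PZ22} still applies. The rerouting itself is recorded by a cocycle with values in the free group.

\subsubsection*{Paper organization}

Section \ref{sec:models} defines finite models of an action, and Section \ref{sec:covers} constructs them for free products. The heights are built in Section \ref{sec:heights}. Section \ref{sec:closing} carries out the rerouting and proves Theorem \ref{thm:main}. The other results are deduced in Section \ref{sec:consequences}, and Section \ref{sec:open} lists some open questions.

\subsubsection*{Notation}

All groups are countable and act on the right. We write $[N]=\{1,\dots,N\}$, and $\ncl{\cdot}$ denotes normal closure. Given a sequence of finite sets $\Omega_n$, a statement holds for \textbf{almost every} $y\in\Omega_n$ if it fails for $o(|\Omega_n|)$ points as $n\to\infty$. The index $n$ is usually suppressed.

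\subsection{Related works}\label{subsec:related}

\subsubsection*{Soficity of one-relator groups}

Residually finite groups are sofic. This covers one-relator groups with torsion \cite{Wis21}, those with negative immersions \cite{Lin25}, and generic ones with at least three generators \cite{SS11}. Two recent preprints \cite{OAI26a,OAI26b} show that a one-relator group without Baumslag--Solitar subgroups is hyperbolic and virtually compact special, and so residually finite. We do not use these results. Residual finiteness cannot settle the general case, since it fails for large families of one-relator groups \cite{Bau69,BMT07}.

Soficity is also preserved by extensions with amenable quotient \cite{ES06} and by amalgams and HNN extensions over amenable subgroups \cite{CD11,ES11,Pau11}. This applies to Baumslag's group \cite{Ban11}. It does not apply to the Magnus hierarchy of a general one-relator group, whose edge groups are free of arbitrary rank. The second item of Corollary \ref{cor:products} handles amalgams over such groups.

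\subsubsection*{Sofic actions}

Lemma \ref{lem:amenable} and Proposition \ref{prop:free} are known: see \cite{Pau11}, as well as \cite{ES06} for free products of groups and \cite{EL10} for treeable equivalence relations. We include proofs to keep the paper self-contained. The proof of Proposition \ref{prop:free} follows the method of sub-covers and resolutions of \cite{PZ22}.

\subsubsection*{Extremal edges and cost}

We rely on the theory of one-relator products due to Brodski\u{\i} \cite{Bro84} and Howie \cite{How81,How82}. Selecting an extremal edge of a relator by successive maps to $\Z$ goes back to Magnus' method and to Howie's towers. It also underlies the bislim structures of Helfer and Wise \cite{HW16} and the stackings of Louder and Wilton \cite{LW17}. Our height spaces come from the standard construction of co-induced actions.

The result closest in spirit to Proposition \ref{prop:cocycle} is the theorem of Poulin and Wr\'obel \cite{PW25} that an infinite group $\gen{S\mid v^{m}}$, with $v$ a non-power, has cost $|S|-1/m$. It says that in a suitable action one can discard almost one edge per relator cell without disconnecting the orbits. For soficity we need to express the discarded edges by words that satisfy the relation already in the free group.

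\section{Finite models of an action}\label{sec:models}

For a group $\Gamma$, a \textbf{$\Gamma$-space} is a compact, metrizable, totally disconnected space $Z$, with an action of $\Gamma$ by homeomorphisms and an invariant Borel probability measure $\mu$. Every measure preserving action on a standard probability space is isomorphic to one of these: take the Stone space of a countable invariant algebra that generates the Borel sets.

\begin{defn}[Models]\label{def:model}
A \textbf{model} of a $\Gamma$-space $Z$ is a sequence of triples $(\Omega,\sigma,\lambda)$, consisting of a non-empty finite set $\Omega$ and maps $\sigma\colon\Gamma\to\Sym(\Omega)$ and $\lambda\colon\Omega\to Z$, such that for all $\gamma,\gamma'\in\Gamma$ and all clopen $U\subseteq Z$:
\begin{itemize}
\item[(M1)] $y\sigma(\gamma\gamma')=y\sigma(\gamma)\sigma(\gamma')$ for almost every $y$;
\item[(M2)] if $\gamma\ne1$, then $y\sigma(\gamma)\ne y$ for almost every $y$;
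\item[(M3)] $\lambda(y\sigma(\gamma))\in U\iff\lambda(y)\gamma\in U$ for almost every $y$;
\item[(M4)] $|\lambda^{-1}(U)|/|\Omega|\to\mu(U)$.
\end{itemize}
The action is \textbf{sofic} if it has a model, and $\Gamma$ is \textbf{action-sofic} if every $\Gamma$-space has a model.
\end{defn}

This is the definition of \cite{Pau11}, written without ultraproducts. The action on $Z$ need not be free, and $\Gamma$ is sofic precisely when the one-point space has a model. Note that (M1) forces $y\sigma(1)=y$ for almost every $y$.

\begin{rem}\label{rem:finite}
Call each instance of (M1)--(M4) a \emph{requirement}. Its \emph{error} for a given triple is the proportion of offending points, or the absolute difference between the two sides in (M4). As $Z$ has countably many clopen sets, there are countably many requirements. So $Z$ has a model if and only if, for every finite list of requirements and every $\eta>0$, some triple meets them all with error at most $\eta$.
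\end{rem}

\begin{lem}\label{lem:amenable}
Amenable groups are action-sofic.
\end{lem}

\begin{proof}
Let $T_n\subseteq\Gamma$ be non-empty finite sets with $|T_n\gamma\setminus T_n|=o(|T_n|)$ for all $\gamma$, and let $U_1,U_2,\dots$ enumerate the clopen subsets of $Z$. Fix $n$. By the law of large numbers and the invariance of $\mu$, there are points $z_1,\dots,z_k\in Z$ such that for all $g\in T_n$ and $i\le n$, the proportion of indices $j$ with $z_jg\in U_i$ is within $1/n$ of $\mu(U_i)$. Put $\Omega=T_n\times[k]$ and $\lambda(g,j)=z_jg$. Let $\sigma(\gamma)$ be any permutation which sends $(g,j)$ to $(g\gamma,j)$ whenever $g\gamma\in T_n$. The choice of $T_n$ gives (M1)--(M3), and the choice of the points gives (M4).
\end{proof}

\section{Colored random covers of a free product}\label{sec:covers}

In this section we prove the following.

\begin{prop}\label{prop:free}
Let $\Gamma=A*B$ and let $Z$ be a $\Gamma$-space which has a model as an $A$-space and a model as a $B$-space. Then $Z$ has a model as a $\Gamma$-space. In particular, free products preserve both soficity and action-soficity.
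\end{prop}

\subsection{The random cover and its sub-covers}

Let $(\Omega,\sigma,\lambda)$ and $(\Omega',\sigma',\lambda')$ be the given models for $A$ and for $B$. Taking disjoint unions of copies, we may assume that $|\Omega|=|\Omega'|=N$ and that $N\to\infty$.

Fix a finite clopen partition $\mathcal P$ of $Z$. Color each point of $\Omega$ and of $\Omega'$ by the cell of $\mathcal P$ that contains its image in $Z$. By (M4), a color $P$ is used $(\mu(P)+o(1))N$ times on each side. After recoloring $o(N)$ points, each color is used equally often on the two sides, and the colors of measure zero are not used. So there is $\delta>0$ such that, for large $N$, every color in use appears at least $\delta N$ times on each side.

Let $\tau\colon\Omega\to\Omega'$ be a uniformly random color-preserving bijection. Define a graph $X_\tau$ on $\Omega\sqcup\Omega'$ as follows. It has a directed edge labeled $a$ from $y$ to $y\sigma(a)$ for all $y\in\Omega$ and $a\in A$. It has a directed edge labeled $b$ from $y'$ to $y'\sigma'(b)$ for all $y'\in\Omega'$ and $b\in B$. Finally, it has a \textbf{bridge} between $y$ and $y\tau$ for all $y\in\Omega$. This graph plays the role of the random cover of a graph of spaces in \cite{PZ22}.

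A \textbf{sub-cover} is a finite graph $Y$ of the same kind. Its vertices are divided into two sides, with $A$-labeled edges on the first side, $B$-labeled edges on the second, and bridges forming a partial matching between the sides. The \textbf{pieces} of $Y$ are the components that remain when the bridges are removed. If $Y$ has $c(Y)$ pieces and $e(Y)$ bridges, put
\[
\chi(Y)\defi c(Y)-e(Y).
\]
An embedding of $Y$ in $X_\tau$ is an injective morphism which preserves sides, labels, directions and bridges. The next lemma is a colored, one-sided version of \cite[Thm.~2.6]{PZ22}.

\begin{lem}\label{lem:emb}
The expected number of embeddings of a sub-cover $Y$ in $X_\tau$ is $O(N^{\chi(Y)})$.
\end{lem}

\begin{proof}
The labeled edges of $X_\tau$ do not depend on $\tau$, and the edges with a given label form the graph of a permutation. So an embedding of a piece is determined by the image of one vertex, and there are at most $N^{c(Y)}$ ways to embed the pieces. Each of them extends to $Y$ only if $\tau$ takes prescribed values at $e(Y)$ distinct points. This has probability at most $(\delta N-e(Y))^{-e(Y)}$.
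\end{proof}

\subsection{The model for the free product}

\begin{proof}[Proof of Proposition \ref{prop:free}]
Define $\rho\colon\Gamma\to\Sym(\Omega)$ by $\rho(1)=\mathrm{id}$, by $\rho(a)=\sigma(a)$ and $\rho(b)=\tau\sigma'(b)\tau^{-1}$ for non-trivial $a\in A$ and $b\in B$, and by multiplying along normal forms. We check a given finite list of requirements for $(\Omega,\rho,\lambda)$. Condition (M4) is inherited. Condition (M1) follows, uniformly in $\tau$, from (M1) for the two factors, since permutations preserve the size of an exceptional set.

Consider (M3). It holds for elements of $A$. Let $1\ne b\in B$, and suppose that $U$ and $Ub^{-1}$ are unions of cells of $\mathcal P$. Then, uniformly in $\tau$, for almost every $y$ we have
\[
\lambda(y\rho(b))\in U\iff\lambda'(y\tau\sigma'(b))\in U\iff\lambda'(y\tau)\in Ub^{-1}\iff\lambda(y)\in Ub^{-1}.
\]
For general $\gamma$, apply this to the syllables of $\gamma$ and to the corresponding translates of $U$. Thus any finite list of instances of (M3) holds once $\mathcal P$ is fine enough. Fix such a partition.

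It remains to consider (M2). By (M1), conjugating $\gamma$ changes $\fix\,\rho(\gamma)$ by $o(N)$. Non-trivial elements of the factors have $o(N)$ fixed points, so we may assume that $\gamma=a_1b_1\cdots a_kb_k$ with $k\ge1$ and all syllables non-trivial. A fixed point $y$ of $\rho(\gamma)$ determines a closed walk of length $4k$ in $X_\tau$: an $a_1$-edge, a bridge, a $b_1$-edge, a bridge, and so on. The starting vertex of each step is the image of $y$ under a bijection. Hence the number of $y$ for which some labeled edge of the walk is a loop is at most
\[
\sum_{i=1}^{k}\bigl(\fix\,\sigma(a_i)+\fix\,\sigma'(b_i)\bigr)=o(N).
\]

For every other fixed point, the image of the walk is an embedded copy of a pointed sub-cover $Y$ which is a quotient of the labeled $4k$-cycle and has no loops. There are finitely many such quotients; they form a resolution in the language of \cite{PZ22}. Every vertex of $Y$ lies on exactly one bridge, so $Y$ has $2e(Y)$ vertices. Every vertex also lies on a labeled edge that is not a loop, so each piece has at least two vertices. Therefore $\chi(Y)\le0$, and Lemma \ref{lem:emb} gives
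\[
\E[\fix\,\rho(\gamma)]\le o(N)+O(1).
\]
By Markov's inequality, for large $N$ some $\tau$ meets the finitely many instances of (M2) with arbitrarily small error. Remark \ref{rem:finite} completes the proof.
\end{proof}

\section{Heights along the relator\label{sec:heights}}

\subsection{The edges of the relator}

We use the following classical facts. For free factors, the first is due to Magnus and the third to Weinbaum \cite{Wei72}.

\begin{thm}[{Brodski\u{\i} \cite{Bro84}, Howie \cite{How81}, \cite[Thm.~4.2 and Cor.~3.4]{How82}}]\label{thm:BH}
Let $G_1$ and $G_2$ be locally indicable. Let $R\in G_1*G_2$ be cyclically reduced of syllable length at least $2$, and not a proper power. Put $L=(G_1*G_2)/\ncl{R}$. Then:
\begin{enumerate}
\item $G_1$ and $G_2$ embed in $L$;
\item $L$ is locally indicable;
\item no non-empty proper block of consecutive syllables of $R$ is trivial in $L$.
\end{enumerate}
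\end{thm}

Let $B$ be a group, and consider an expression
\begin{equation}\label{eq:r}
r=x^{\epsilon_1}b_1x^{\epsilon_2}b_2\cdots x^{\epsilon_d}b_d\in B*\gen{x},\qquad d\ge1,\quad\epsilon_j=\pm1,\quad b_j\in B.
\end{equation}
The $j$-th $x$-edge on the path spelled by $r$ has its initial vertex at
\begin{equation}\label{eq:t}
t_j\defi
\begin{cases}
x^{\epsilon_1}b_1\cdots x^{\epsilon_{j-1}}b_{j-1}&\text{if }\epsilon_j=1,\\
x^{\epsilon_1}b_1\cdots x^{\epsilon_{j-1}}b_{j-1}x^{-1}&\text{if }\epsilon_j=-1.
\end{cases}
\end{equation}
We use the same symbols for the images of these elements in quotient groups. The rest of this section and the next one take place in the following setting.

\begin{assumption}\label{assu}
We have $\Gamma=B*\gen{x}$ and $G=\Gamma/\ncl{r}$, with $r$ as in \eqref{eq:r}. There are a subgroup $G_0\le G$ containing $t_1,\dots,t_d$ and a homomorphism $\psi$ from $G_0$ to a locally indicable group, such that $\psi(t_1),\dots,\psi(t_d)$ are pairwise distinct.
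\end{assumption}

\begin{lem}\label{lem:setup}
Let $A$, $A_0$ and $w$ be as in Theorem \ref{thm:main}. There are a finite cyclic group $C$ and a word $r$ satisfying Assumption \ref{assu} with $B=A*C$, such that the inclusion $A*\gen{x}\le\Gamma$ induces an isomorphism $(A*\gen{x})/\ncl{w}\cong G$.
\end{lem}

\begin{proof}
Write $w=v^m$, where $m\ge1$ and $v$ is not a proper power in $A_0*\gen{x}$. After conjugating and possibly inverting, we have
\[
v=x^{\epsilon_1}a_1\cdots x^{\epsilon_d}a_d,\qquad d\ge1,\quad\epsilon_1=1,\quad a_j\in A_0,
\]
where $a_j\ne1$ whenever $\epsilon_j\ne\epsilon_{j+1}$, with indices modulo $d$. Let $C=\gen{c\mid c^m}$ and $r=vc^{-1}$. Eliminating $c$ gives the required isomorphism. The elements $t_j$ of $r$ are those of $v$, and they lie in $A_0*\gen{x}$.

Put $L=(A_0*\gen{x})/\ncl{v}$. We claim that $L$ is locally indicable, that $A_0$ embeds in $L$, and that the $t_j$ are distinct in $L$. Add a free generator $y$, and let $\alpha$ be the automorphism of $A_0*\gen{y}*\gen{x}$ which sends $x$ to $xy$ and fixes $A_0$ and $y$. Then
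\[
\alpha(v)=x^{\epsilon_1}a_1'\cdots x^{\epsilon_d}a_d',
\]
where $a_j'$ equals $ya_j$, $ya_jy^{-1}$, $a_j$ or $a_jy^{-1}$ according as $(\epsilon_j,\epsilon_{j+1})$ equals $(1,1)$, $(1,-1)$, $(-1,1)$ or $(-1,-1)$. No $a_j'$ is trivial. So $\alpha(v)$ is cyclically reduced of syllable length $2d$ in the free product of the locally indicable groups $A_0*\gen{y}$ and $\gen{x}$. It is not a proper power, since $A_0*\gen{x}$ is a retract of this free product. Moreover, $\alpha(t_j)$ consists of the first $2j-2$ syllables of $\alpha(v)$ if $\epsilon_j=1$, and of the first $2j-1$ syllables otherwise. Since $\alpha$ identifies $L*\gen{y}$ with the quotient by $\ncl{\alpha(v)}$, the claim follows from Theorem \ref{thm:BH}.

Now let $G_0=(A_0*\gen{x})/\ncl{v^m}$, and let $\psi\colon G_0\to L$ be the quotient map. As $A_0$ embeds in $L$, it embeds in $G_0$. Hence $G=A*_{A_0}G_0$ contains $G_0$, and Assumption \ref{assu} holds.
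\end{proof}

\subsection{A height function with finitely many values}

Order $\Z^p$ lexicographically, with the first coordinate the most significant.

\begin{prop}\label{prop:heights}
Under Assumption \ref{assu}, there is an index $j_*\in[d]$ with the following property. Put $s_j=t_{j_*}^{-1}t_j$. For every $\varepsilon>0$ there are a $G$-space $Z$, a locally constant function $h\colon Z\to\Z^p$ for some $p\ge0$, and a clopen set $E\subseteq Z$ with $\mu(E)\le\varepsilon$, such that
\begin{equation}\label{eq:descent}
h(zs_j)<h(z)\qquad\text{for all }z\in Z\setminus E\text{ and all }j\ne j_*.
\end{equation}
\end{prop}

\begin{proof}
We first define sets $[d]=J_1\supsetneq J_2\supsetneq\cdots$. Suppose that $|J_i|\ge2$, and put
\[
H_i\defi\gen{t_j^{-1}t_{j'}\mid j,j'\in J_i}\le G_0.
\]
The group $\psi(H_i)$ is finitely generated and non-trivial, so there is an epimorphism $\phi_i\colon H_i\to\Z$. Fix $j_0\in J_i$, and let $J_{i+1}$ be the set of those $j\in J_i$ for which $\phi_i(t_{j_0}^{-1}t_j)$ is maximal. This is a proper subset of $J_i$, because the elements $t_{j_0}^{-1}t_j$ generate $H_i$, one of them is trivial, and $\phi_i\ne0$. After $p\le d-1$ steps we reach a singleton $J_{p+1}=\{j_*\}$. For $i\le p$ and $j\in J_i$ we then have
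\begin{equation}\label{eq:signs}
s_j\in H_i\quad\text{and}\quad\phi_i(s_j)\le0,\qquad\text{with equality if and only if }j\in J_{i+1}.
\end{equation}
Let $\ell\ge1$ be an integer bounding all the numbers $|\phi_i(s_j)|$ in \eqref{eq:signs}, and choose an integer $M>\ell$ with $p\ell/M\le\varepsilon$.

For $i\le p$ define
\[
Z_i\defi\bigl\{f\colon G\to\Z/M\Z\;\big|\;f(gs)=f(g)+\phi_i(s)\text{ for all }g\in G,\ s\in H_i\bigr\},
\]
with the action $(f\cdot\gamma)(g)=f(\gamma g)$. The values of $f$ on a set of representatives of the cosets $gH_i$ may be chosen arbitrarily. So $Z_i$ is a coset of the compact group $(\Z/M\Z)^{G/H_i}$ inside $(\Z/M\Z)^{G}$. The group $G$ acts by automorphisms of $(\Z/M\Z)^G$ which preserve this coset, and so it preserves its Haar measure. Let $h_i(f)\in\{0,\dots,M-1\}$ represent $f(1)$. Then $h_i$ is locally constant and uniformly distributed, and
\begin{equation}\label{eq:shift}
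h_i(f\cdot s)\equiv h_i(f)+\phi_i(s)\pmod M\qquad\text{for all }s\in H_i.
\end{equation}

Let $Z=Z_1\times\dots\times Z_p$, with the diagonal action and the product measure, and let $h=(h_1,\dots,h_p)$. (If $d=1$, then $p=0$ and $Z$ is a point.) Let $E$ be the set where $h_i<\ell$ for some $i$. Then $\mu(E)\le p\ell/M\le\varepsilon$.

Take $z\notin E$ and $j\ne j_*$, and let $i$ be the index with $j\in J_i\setminus J_{i+1}$. By \eqref{eq:signs} and \eqref{eq:shift}, the first $i-1$ coordinates of $h(zs_j)$ and $h(z)$ agree. Since $-\ell\le\phi_i(s_j)<0$ and $h_i(z)\ge\ell$, the $i$-th coordinate of $h(zs_j)$ is the integer $h_i(z)+\phi_i(s_j)$, which is smaller than $h_i(z)$. This proves \eqref{eq:descent}.
\end{proof}

\begin{example}
Present Baumslag's group with generators $a,x$ and relator
\[
r=x^{-1}a^{-1}\cdot xa\cdot x^{-1}a\cdot xa^{-2}.
\]
With $b=xax^{-1}$, the relation reads $a^{-1}ba=b^2$. The four elements $t_1^{-1}t_j$ are $1$, $a^{-1}$, $a^{-1}b$ and $b^2$, so $H_1=\gen{a,b}$ is the Baumslag--Solitar group $\mathrm{BS}(1,2)$. Taking $\phi_1(a)=1$ and $\phi_1(b)=0$ gives $J_2=\{1,4\}$ and $H_2=\gen{b^2}$. Taking $\phi_2(b^2)=1$ gives $j_*=4$. Neither $\phi_1$ nor $\phi_2$ extends to $G$, and both $H_1$ and $H_2$ die in every finite quotient of $G$. This is why the heights live on an infinite space.
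\end{example}

\section{Closing up the relator}\label{sec:closing}

\subsection{The rerouting cocycle}

Suppose that $\Gamma=B*\gen{x}$ acts on a set $Z$. A \textbf{cocycle} is a map $\theta\colon Z\times\Gamma\to\Gamma$ such that
\begin{equation}\label{eq:cocycle}
\theta(z,\gamma\gamma')=\theta(z,\gamma)\,\theta(z\gamma,\gamma').
\end{equation}
Every function $\xi\colon Z\to\Gamma$ determines a unique cocycle with
\begin{equation}\label{eq:generators}
\theta(z,x)=\xi(z)\qquad\text{and}\qquad\theta(z,b)=b\quad\text{for all }b\in B.
\end{equation}
Indeed, the formulas $(z,g)\cdot x=(zx,g\xi(z))$ and $(z,g)\cdot b=(zb,gb)$ define an action of the free product on $Z\times\Gamma$, and this action has the form $(z,g)\cdot\gamma=(z\gamma,g\,\theta(z,\gamma))$. Since $\theta(z,x^{-1})=\xi(zx^{-1})^{-1}$, equations \eqref{eq:r} and \eqref{eq:t} give
\begin{equation}\label{eq:theta-r}
\theta(z,r)=\xi(zt_1)^{\epsilon_1}b_1\,\xi(zt_2)^{\epsilon_2}b_2\cdots\xi(zt_d)^{\epsilon_d}b_d.
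\end{equation}
One should think of $\xi(z)$ as the old path which the new $x$-edge at $z$ replaces.

\begin{prop}\label{prop:cocycle}
Under Assumption \ref{assu}, for every $\varepsilon>0$ there are a $G$-space $Z$, regarded also as a $\Gamma$-space, and a cocycle $\theta\colon Z\times\Gamma\to\Gamma$ of the form \eqref{eq:generators}, such that for all $\gamma\in\Gamma$:
\begin{enumerate}
\item the function $\theta(\cdot,\gamma)$ is locally constant;
\item for every $z$, the elements $\theta(z,\gamma)$ and $\gamma$ have the same image in $G$;
\item if $\gamma$ is a product of $q$ conjugates of $r^{\pm1}$, then $\mu\{z\mid\theta(z,\gamma)\ne1\}\le q\varepsilon$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $Z$, $h$, $E$ and $j_*$ from Proposition \ref{prop:heights}. As $Z$ is compact, $h$ takes finitely many values, and we define $\xi(z)$ by induction on $h(z)$. For $z\in E$ put $\xi(z)=x$. For $z\notin E$, the elements $\xi(zs_j)$ with $j\ne j_*$ have already been defined, by \eqref{eq:descent}. Since $s_{j_*}=1$, the unknown $\xi(z)$ occurs exactly once in the equation
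\begin{equation}\label{eq:solve}
\xi(zs_1)^{\epsilon_1}b_1\,\xi(zs_2)^{\epsilon_2}b_2\cdots\xi(zs_d)^{\epsilon_d}b_d=1.
\end{equation}
We let $\xi(z)$ be its unique solution in $\Gamma$.

The set $E$ and the level sets of $h$ are clopen, so $\xi$ is locally constant by the same induction. We also claim that $\xi(z)$ has the same image in $G$ as $x$. This is clear on $E$. For $z\notin E$, assume it for the points $zs_j$ with $j\ne j_*$, and project \eqref{eq:solve} to $G$. The resulting equation has a unique solution, and $x$ is a solution because $r=1$ in $G$. The claim follows. So the cocycle determined by $\xi$ has the first two properties on generators, and by \eqref{eq:cocycle} it has them in general.

We have $zt_j=(zt_{j_*})s_j$. Comparing \eqref{eq:theta-r} with \eqref{eq:solve}, we find that $\theta(z,r)=1$ whenever $zt_{j_*}\notin E$. Thus $\theta(\cdot,r)$ is trivial outside a set of measure at most $\varepsilon$. The subgroup $\ncl{r}$ acts trivially on $Z$. Hence, by \eqref{eq:cocycle}, each $\theta(z,\cdot)$ restricts to a homomorphism on $\ncl{r}$, and
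\[
\theta(z,grg^{-1})=\theta(z,g)\,\theta(zg,r)\,\theta(z,g)^{-1}\qquad\text{for all }g\in\Gamma.
\]
The third property now follows from the invariance of $\mu$.
\end{proof}

\subsection{Rerouting a finite model}

\begin{lem}\label{lem:twist}
Let $Z$ be a $G$-space, and let $\theta$ be a cocycle with the first two properties of Proposition \ref{prop:cocycle}. Let $(\Omega,\sigma,\lambda)$ be a model of $Z$ as a $\Gamma$-space. Then there are maps $\sigma^\theta\colon\Gamma\to\Sym(\Omega)$ such that for every $\gamma$,
\begin{equation}\label{eq:twist}
y\sigma^\theta(\gamma)=y\sigma\bigl(\theta(\lambda(y),\gamma)\bigr)\qquad\text{for almost every }y.
\end{equation}
The triples $(\Omega,\sigma^\theta,\lambda)$ satisfy (M1), (M3) and (M4), and they satisfy (M2) for every $\gamma\notin\ncl{r}$.
\end{lem}

\begin{proof}
Denote the right hand side of \eqref{eq:twist} by $f_\gamma(y)$. The function $\theta(\cdot,\gamma)$ takes finitely many values, and each of them acts on $Z$ as $\gamma$ does. Applying (M3) to these values shows that for every clopen $U$,
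\begin{equation}\label{eq:f-equivariant}
\lambda(f_\gamma(y))\in U\iff\lambda(y)\gamma\in U\qquad\text{for almost every }y.
\end{equation}
Letting $U$ run over the level sets of $\theta(\cdot,\gamma')$, we get $\theta(\lambda(f_\gamma(y)),\gamma')=\theta(\lambda(y)\gamma,\gamma')$ for almost every $y$. Now apply (M1) to the finitely many pairs of values of $\theta(\cdot,\gamma)$ and $\theta(\cdot,\gamma')$. Together with \eqref{eq:cocycle}, this gives
\begin{equation}\label{eq:f-mult}
f_{\gamma'}(f_\gamma(y))=y\sigma\bigl(\theta(\lambda(y),\gamma)\,\theta(\lambda(y)\gamma,\gamma')\bigr)=f_{\gamma\gamma'}(y)\qquad\text{for almost every }y.
\end{equation}

In particular, $f_{\gamma^{-1}}(f_\gamma(y))=y\sigma(1)=y$ for almost every $y$. So $f_\gamma$ is injective outside a set of $o(|\Omega|)$ points, and it agrees almost everywhere with a permutation, which we call $\sigma^\theta(\gamma)$. Conditions (M1) and (M3) follow from \eqref{eq:f-mult} and \eqref{eq:f-equivariant}, and (M4) is unchanged. Finally, if $\gamma\notin\ncl{r}$, then none of the finitely many values of $\theta(\cdot,\gamma)$ is trivial. So $f_\gamma$ has $o(|\Omega|)$ fixed points, by (M2) for $\sigma$.
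\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:setup}, we may work under Assumption \ref{assu} with $\Gamma=A*C*\gen{x}$. This group is action-sofic by Lemma \ref{lem:amenable} and Proposition \ref{prop:free}.

Let $Z_0$ be a $G$-space. Fix a finite list of requirements for $Z_0$ and a number $\eta>0$. Choose a set-theoretic section $\iota\colon G\to\Gamma$. For each pair $g,g'$ occurring in an instance of (M1) on the list, write
\[
\iota(gg')=\kappa_{g,g'}\,\iota(g)\,\iota(g'),\qquad\kappa_{g,g'}\in\ncl{r}.
\]
Choose $q\ge1$ so that each $\kappa_{g,g'}$ is a product of at most $q$ conjugates of $r^{\pm1}$. Only now choose $\varepsilon=\eta/(2q)$, and take $Z$ and $\theta$ from Proposition \ref{prop:cocycle}. Pull $\theta$ back to the $G$-space $Z_0\times Z$ with the product measure. As a $\Gamma$-space, $Z_0\times Z$ has a model $(\Omega,\sigma,\lambda)$. Let $\lambda_0\colon\Omega\to Z_0$ be the first coordinate of $\lambda$, and put
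\[
\bar\sigma(g)\defi\sigma^\theta(\iota(g))\qquad\text{for }g\in G.
\]

By Lemma \ref{lem:twist}, the triples $(\Omega,\bar\sigma,\lambda_0)$ satisfy (M2), (M3) and (M4) for the $G$-space $Z_0$. As for (M1), the same lemma shows that $\bar\sigma(gg')$ agrees almost everywhere with $\sigma^\theta(\kappa_{g,g'})\,\bar\sigma(g)\,\bar\sigma(g')$. By \eqref{eq:twist}, the permutation $\sigma^\theta(\kappa_{g,g'})$ fixes almost every $y$ with $\theta(\lambda(y),\kappa_{g,g'})=1$. This is a clopen condition on $\lambda(y)$, which holds on a set of measure at least $1-q\varepsilon$. By (M4), the error in each listed instance of (M1) is therefore at most $\eta/2+o(1)$.

So a late enough triple in the sequence meets all the listed requirements with error at most $\eta$. By Remark \ref{rem:finite}, $Z_0$ has a model.
\end{proof}

\section{One-relator groups, products and surface quotients}\label{sec:consequences}

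\begin{proof}[Proof of Corollary \ref{cor:products} and of Theorem \ref{thm:sofic}]
Finitely generated free groups are action-sofic by Lemma \ref{lem:amenable} and Proposition \ref{prop:free}. Let $1\ne w\in\F$ be cyclically reduced, let $x$ be a letter occurring in it, and write $\F=\F'*\gen{x}$. Theorem \ref{thm:main} with $A=A_0=\F'$ proves the first item, and with it Theorem \ref{thm:sofic}.

For the second item, let $Q=\F/\ncl{w}$. Extend a basis of $M$ to a basis of $\F$, and take $w$ cyclically reduced. Then $w$ contains a letter $x\notin M$, and we write $\F=M*\F'*\gen{x}$. We have
\[
A*_MQ=\bigl((A*\F')*\gen{x}\bigr)/\ncl{w}.
\]
Theorem \ref{thm:main} applies to the action-sofic group $A*\F'$ and its free subgroup $M*\F'$.

For the third item, put $G=(A*B)/\ncl{w}$. We may assume that $w=a_1b_1\cdots a_kb_k$ with $k\ge1$ and non-trivial syllables. The automorphism of $A*B*\gen{x}$ which conjugates $B$ by $x$, and fixes $A$ and $x$, sends $w$ to
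\[
w'=a_1xb_1x^{-1}\cdots a_kxb_kx^{-1}.
\]
This word is not conjugate into the locally indicable, action-sofic group $A*B$. By Theorem \ref{thm:main}, the group $(A*B*\gen{x})/\ncl{w'}\cong G*\gen{x}$ is action-sofic. Any $G$-space becomes a $(G*\gen{x})$-space if $x$ acts trivially, and a model of the latter restricts to a model of the former.
\end{proof}

\subsubsection*{The proof of Theorem \ref{thm:stats}}

The plan is to fix one finite model, and then take random covers of it through Theorem \ref{thm:PZ}.

\begin{proof}[Proof of Theorem \ref{thm:stats}]
Write $\F=\F'*\gen{x}$ as above. Lemma \ref{lem:setup} gives $\Gamma=\F*C$ with $C=\gen{c\mid c^m}$, and $G=\Gamma/\ncl{r}$. In particular $w\in\ncl{r}$. By Proposition \ref{prop:cocycle}, there are $Z$ and $\theta$ such that $\theta(\cdot,w)$ is trivial outside a set of measure at most $\varepsilon/2$. Let $(\Omega,\sigma,\lambda)$ be a model of the $\Gamma$-space $Z$, and let $\sigma^\theta$ be as in Lemma \ref{lem:twist}.

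We define a genuine action of $\Gamma$ on $\Omega$. Each basis element $s$ of $\F$ acts by $\sigma^\theta(s)$. The element $c$ acts by $\sigma^\theta(c)$ on the cycles of this permutation whose length divides $m$, and trivially elsewhere. By (M1), for every $\gamma$ we have $y\gamma=y\sigma^\theta(\gamma)$ for almost every $y$.

Let $\beta\colon\Omega\times\Gamma\to\Gamma$ be the cocycle over this action determined, as in \eqref{eq:generators}, by $\beta(y,x)=\theta(\lambda(y),x)$. For \emph{all} $y$ and $\gamma$, the elements $\beta(y,\gamma)$ and $\gamma$ have the same image in $G$, since this holds on generators. By (M3) and induction on the length of $\gamma$, we also have $\beta(y,\gamma)=\theta(\lambda(y),\gamma)$ for almost every $y$. Taking $\gamma=w$ and using \eqref{eq:twist} and (M4), we can fix one triple in the sequence for which
\begin{equation}\label{eq:closed}
yw=y\quad\text{and}\quad\beta(y,w)=1\qquad\text{for at least }(1-\varepsilon)|\Omega|\text{ points }y.
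\end{equation}
Put $D=|\Omega|$.

Let $\varphi\colon\Gamma\to S_N$ be a uniformly random homomorphism. By \eqref{eq:cocycle}, the formula
\[
(y,i)\,\Phi_N(\gamma)\defi\bigl(y\gamma,\ i\,\varphi(\beta(y,\gamma))\bigr)
\]
defines an action of $\F$ on $\Omega\times[N]$. The first assertion follows from \eqref{eq:closed}. Moreover,
\[
\E[\fix\,\Phi_N(\gamma)]=\sum_{y\in\Omega\,:\,y\gamma=y}\E\bigl[\fix\,\varphi(\beta(y,\gamma))\bigr].
\]
If $\gamma$ has infinite order in $G$, then each $\beta(y,\gamma)$ has infinite order in $\Gamma$. If $\gamma$ has order $q$ in $G$, then the order of $\beta(y,\gamma)$ is infinite or a multiple of $q$. The other two assertions now follow from Theorem \ref{thm:PZ}, applied to the free product $\Gamma=\F*C$.
\end{proof}

\subsubsection*{The proof of Theorem \ref{thm:surface}}

We use that soficity is preserved by direct limits and by extensions with amenable quotient \cite[Thm.~1]{ES06}. The decomposition of an infinite cyclic cover in the proof follows Hempel \cite{Hem90}.

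\begin{proof}[Proof of Theorem \ref{thm:surface}]
Every factor of $\Gamma$ is locally indicable, and is action-sofic by Corollary \ref{cor:products}. The same holds for free products of factors. If $\gamma$ is not conjugate into a factor, the third item of Corollary \ref{cor:products} applies, with $A$ a factor that occurs in a cyclically reduced conjugate of $\gamma$ and $B$ the free product of the others. Otherwise, Proposition \ref{prop:free} reduces us to a single factor. By Theorem \ref{thm:sofic}, it remains to treat $1\ne\gamma\in\Lambda$, where
\[
\Lambda=\gen{a_1,b_1,\dots,a_g,b_g\mid[b_1,a_1]\cdots[b_g,a_g]},\qquad[b,a]=b^{-1}a^{-1}ba,\quad g\ge2.
\]
Write $a=a_1$, $b=b_1$ and $S=\{a_2,b_2,\dots,a_g,b_g\}$. The relation reads $a^{-1}ba=bu$, where $u$ is a word in $S$.

Some epimorphism $\Lambda\to\Z$ kills $\gamma$, and $\mathrm{Aut}(\Lambda)$ acts transitively on these epimorphisms, since its image in $\mathrm{GL}_{2g}(\Z)$ contains $\mathrm{Sp}_{2g}(\Z)$. So we may assume that $\gamma$ lies in the kernel $K$ of the exponent sum in $a$. We may also assume that $\gamma$ is not conjugate to a power of $b$. Indeed, if it is, then a cyclic shift of the indices turns it into a conjugate of a power of $b_2$. This element lies in $K$, and the abelianization shows that it is not conjugate to a power of $b$.

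Write $z^{(i)}=a^{-i}za^i$. By the Reidemeister--Schreier method, $K$ is generated by the elements $b^{(i)}$ and the sets $S^{(i)}$, for $i\in\Z$, subject only to the relations $b^{(i+1)}=b^{(i)}u^{(i)}$. For $p\le q$, let $K_{p,q}$ be generated by $b^{(p)},\dots,b^{(q)}$ and $S^{(p)},\dots,S^{(q-1)}$. It is free with basis $\{b^{(i)}\}\cup S^{(p)}\cup\dots\cup S^{(q-1)}$, for any $i$ with $p\le i\le q$.

Let $n$ be minimal such that some conjugate of $\gamma$ in $\Lambda$ lies in $K_{0,n}$, and replace $\gamma$ by this conjugate. Since $K_{0,0}=\gen{b}$, we have $n\ge1$. Put
\[
Q_i=K_{i,i+n}/\ncl{\gamma^{(i)}}\qquad\text{and}\qquad P_q=K_{0,q+n}/\ncl{\gamma^{(0)},\dots,\gamma^{(q)}}.
\]
By the minimality of $n$, both $K_{i,i+n-1}$ and $K_{i+1,i+n}$ are Magnus subgroups of the one-relator group $Q_i$. Now $P_0=Q_0$, and by induction $Q_q$ embeds in $P_q$ and
\[
P_{q+1}=P_q*_{K_{q+1,q+n}}Q_{q+1}.
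\]
By the first two items of Corollary \ref{cor:products}, every $P_q$ is action-sofic.

The normal closure of $\gamma$ in $\Lambda$ is the normal closure in $K$ of all the $\gamma^{(i)}$. So the image of $K$ in $\Lambda/\ncl{\gamma}$ is the direct limit of the groups $K_{-q,q+n}/\ncl{\gamma^{(-q)},\dots,\gamma^{(q)}}\cong P_{2q}$, and it is sofic. It is a normal subgroup with quotient $\Z$. Hence $\Lambda/\ncl{\gamma}$ is sofic.
\end{proof}

\section{Open questions}\label{sec:open}

\subsubsection*{Weaker hypotheses on the factors}

The proof of Theorem \ref{thm:main} needs a model for the action of $A$ on the height space, and we do not know how to obtain one from the soficity of $A$ alone. Is every one-relator product of two locally indicable sofic groups sofic? The height space itself depends on local indicability, so our argument does not cover relators with arbitrary coefficients in finite groups. Does Theorem \ref{thm:surface} remain true if finite factors are allowed, as they are in \cite{PZ22}?

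\subsubsection*{More relators}

Our method adds relators one at a time, each together with a new generator, and this lets every relator cell be paid for by an edge of its own. A homological analogue of this condition is the vanishing of the second $L^2$-Betti number. Is every locally indicable group with a finite aspherical presentation and vanishing second $L^2$-Betti number sofic?

\end{document}
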